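\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\BA}{\mathbb A}\newcommand{\BG}{\mathbb G}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}\newcommand{\CJ}{\mathcal J}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}\newcommand{\CV}{\mathcal V}
\newcommand{\RA}{\mathrm A}\newcommand{\RG}{\mathrm G}\newcommand{\RZ}{\mathrm Z}
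\newcommand{\fo}{\mathfrak o}\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}
\newcommand{\Mloc}{\mathrm M_{\CG,\mu}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\spe}{\mathrm{sp}}
\newcommand{\und}{\underline}\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Integral Hecke operators with parahoric level]{Riemann--Zariski spaces and integral Hecke operators for Shimura varieties with parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hecke algebra at $p$ acts on the coherent cohomology, torsion included, of $p$-integral models of Shimura varieties with parahoric level. We treat Hodge type and the proper case of abelian type, for odd $p$ and tamely ramified groups. For the structure sheaf the whole integral Hecke algebra acts; for other automorphic bundles an order does, which we make explicit for Schur functors of the Hodge bundle. The proof rests on a vanishing theorem: a local model has the same coherent cohomology, locally, as its Riemann--Zariski space. No resolution of singularities is used.
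\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
The coherent cohomology of a $p$-integral model of a Shimura variety can contain torsion classes, which are invisible in characteristic zero. To attach Hecke eigenvalues at $p$ to such classes, one needs an action of the Hecke algebra at $p$ on the integral cohomology itself. When the level at $p$ is hyperspecial, the model is smooth. Fakhruddin and Pilloni \cite{FP} made a precise conjecture about the action in this case, and a proof has been announced by Lee and Madapusi \cite{LM}.

When the level is a general parahoric subgroup, the model is singular and the Hecke algebra need not be commutative. As far as we know, the existence of an action has been open in this case, even for the structure sheaf of the Siegel modular variety with Iwahori level. In this paper we construct the action for tamely ramified groups. We assume $p>2$ throughout.

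\subsection{}
To see the difficulty, consider first the modular curve $X_0(p)$. Its Hecke correspondences have integral models with finite flat projections. A finite flat map has a trace, and the trace commutes with base change. Hence the operators exist integrally, and their relations can be checked on the generic fiber.

For abelian surfaces the projections already have fibers of positive dimension, since the subgroups $\alpha_p\subset\alpha_p^2$ form a projective line. Grothendieck duality often still provides a trace for a single correspondence. But a product of two operators then lives on a derived fiber product, which need not be flat over $\BZ_p$, and the generic fiber no longer controls the relations. For example, the commutativity of the operators constructed in \cite{FP} for unitary groups is left open there, cf. \cite[Rem. 1.4]{FP}.

We avoid this by passing to the limit over all blow-ups. In the limit every Hecke correspondence has a trace of the elementary kind. What has to be shown is that the cohomology does not change in the process.

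\subsection{}
For an integral separated scheme $X$, let $\RZ_X$ be the space of valuation rings of its function field which have a center on $X$. It carries a sheaf $\CO^+$, whose stalk at $V$ is $V$, and a map $\spe\colon\RZ_X\to X$. We call $X$ \emph{valuatively rational} if $R\spe_*\CO^+=\CO_X$. For noetherian $X$, this says that $X$ is normal and that the higher direct images of the structure sheaf of any blow-up of $X$ are killed by a further blow-up.

\begin{theorem}\label{thm:LM}
Let $G$ be a reductive group over $\BQ_p$ which splits over a tamely ramified extension, with $p\nmid|\pi_1(G_{\rm der})|$. Let $\CG$ be a parahoric group scheme for $G$, let $\{\mu\}$ be a minuscule conjugacy class with reflex field $E$, and let $\Mloc$ be the local model of \cite{PZ}. Then $\Mloc\otimes_{O_E}O_{E'}$ is valuatively rational for every finite extension $E'/E$.
\end{theorem}

\subsection{}\label{ss:setup}
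Let $(\RG,\mathrm X)$ be a Shimura datum of abelian type such that $G=\RG_{\BQ_p}$ is as in Theorem \ref{thm:LM}. We assume that the rational points of the center of $\RG$ are discrete in $\RG(\BA_f)$; this is automatic for Hodge type. Let $K=K_pK^p$ with $K_p$ parahoric and $K^p$ sufficiently small. Fix a finite extension $E'$ of a $p$-adic completion $E$ of the reflex field, and put $O=O_{E'}$. Let $\CS$ be the base change to $O$ of the integral model of $\Sh_K$ constructed in \cite{KP}. We let $X$ be one of the following schemes:
\begin{itemize}
\item[(a)] $X=\CS$, if $\CS$ is proper over $O$ or the datum is of Hodge type;
\item[(b)] $X=\ov\CS$, a toroidal compactification for a smooth projective cone decomposition, if the datum is of Hodge type. We then write $D$ for the boundary divisor.
\end{itemize}

For $g\in\RG(\BA_f)$, let $p_1,p_2\colon\Sh_g=\Sh_{K\cap gKg^{-1}}\to\Sh_K$ be the Hecke correspondence, and let $X_g$ be the normalization of $X\times_OX$ in $\Sh_g$. Let $\CV$ be a vector bundle on $X$ whose restriction to $\Sh_K$ comes from a $\RG(\BA_f)$-equivariant bundle on the Shimura tower. This gives isomorphisms $\phi_g\colon p_2^*\CV\to p_1^*\CV$ over $\Sh_g$. We set
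\[
\fa_\CV(g)=\{a\in E'\mid a\phi_g\text{ extends over }X_g\},\qquad
\CH(\CV)=\bigoplus_{KgK}\fa_\CV(g)\cdot[KgK].
\]
All $\fa_\CV(g)$ are non-zero in case (a), and also in case (b) if the generic fiber of $\CV$ is the canonical extension of an automorphic bundle. Our main result is the following.

\begin{theorem}\label{thm:main}
The module $\CH(\CV)$ is an $O$-subalgebra of the Hecke algebra $E'[K\backslash\RG(\BA_f)/K]$. There is a homomorphism of $O$-algebras
\[
\CH(\CV)\longrightarrow\End_{\mathrm D(O)}\big(R\Gamma(X,\CV)\big)
\]
which gives the usual Hecke operators after inverting $p$. In case {\rm (b)}, the same holds for $R\Gamma(X,\CV(-D))$.
\end{theorem}

For $\CV=\CO_X$ we have $1\in\fa_\CV(g)$ for all $g$. Hence \emph{the full parahoric Hecke algebra $O[K_p\backslash G(\BQ_p)/K_p]$ acts on $R\Gamma(X,\CO_X)$}, and so also on the cohomology of $X\otimes O/p^n$. It commutes with the Hecke operators away from $p$.

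For Hodge type we can describe other weights. Let $\CA$ be the semi-abelian scheme over $X$ attached to a symplectic embedding and a $K$-stable lattice, and let $d$ be its relative dimension. In the Siegel case this can be the universal one. For integers $\lambda=(\lambda_1\geq\dots\geq\lambda_d)$, let $\omega^\lambda$ be the bundle obtained from the Hodge bundle $\omega_\CA$ by the Weyl module, or the dual Weyl module, of highest weight $\lambda$. Let $p^{a_1},\dots,p^{a_{2d}}$, with $a_1\leq\dots\leq a_{2d}$, be the elementary divisors on $p$-adic Tate modules of the quasi-isogeny $p_1^*\CA\to p_2^*\CA$ over $\Sh_g$. We take for $\phi_g$ the pull-back by this quasi-isogeny.

\begin{proposition}\label{prop:weights}
We have $p^{-m}[KgK]\in\CH(\omega^\lambda)$ for $m=\sum_{i=1}^d\min(\lambda_ia_i,\lambda_ia_{d+i})$.
\end{proposition}

\subsection{}
Most of the work goes into Theorem \ref{thm:LM}. We replace a tame root of $p$ by a variable $y$, so that the local model becomes a member of a family over a two-dimensional base. This family admits loop rotations, and the transversal slice to each Schubert cell is a cone on which $y$ has degree one. We then argue by descending induction on the cells. The weighted blow-up of the vertex of a slice is a $\BG_m$-quotient of the pull-back of the punctured slice to a nodal curve $ys=y_0$. It is therefore valuatively rational, provided that we carry the induction hypothesis over \emph{all} valuation rings. Finally, the Frobenius splitting of Schubert varieties shows that the weighted blow-up has no higher cohomology.

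\subsection{}
We mention the following earlier work.
\begin{itemize}
\item Besides \cite{FP} and \cite{LM}, integral operators at $p$ for Hilbert modular varieties are constructed by Emerton--Reduzzi--Xiao \cite{ERX} and Diamond \cite{Di}.
\item Boxer and Pilloni \cite{BP} let Hecke operators act on the cohomology of $\CO^+$-lattices over the adic generic fiber. The construction in \S\ref{ss:traces} is an algebraic version of this idea. The new point is that the resulting cohomology is that of the parahoric model.
\item Chatzistamatiou and R\"ulling \cite{CR} prove the vanishing of $R^if_*\CO$, $i>0$, for projective birational maps of excellent regular schemes. H\"ubner \cite{Hu} compares a regular scheme with spaces of valuations, assuming resolution of singularities; see also \cite{MRS}. Proposition \ref{prop:curve} is an analogue of the vanishing theorems of Bartenwerfer \cite{Ba} and van der Put \cite{vdP} for rigid analytic discs.
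\item Local models are Cohen--Macaulay \cite{HR}. Fakhruddin, Haines, Louren\c co and Richarz \cite{FHLR} prove that they are $F$-rational in equal characteristic, and conjecture that they are pseudo-rational in mixed characteristic. Pseudo-rationality only concerns top local cohomology, whereas we need vanishing in all degrees. Yang, Zachos and Zhao \cite{YZZ} resolve some local models of maximal parahoric level.
\item Section \ref{s:cones} adapts the criterion of Flenner \cite{Fl} and Watanabe \cite{Wa} for graded rational singularities. It uses the degree bound of Hochster--Roberts \cite{HoR}, slices in the manner of Kazhdan--Lusztig \cite{KL}, and a $\BG_m$-version of Boutot's theorem \cite{Bo}.
\end{itemize}

\subsection{}
Some questions remain. The order $\CH(\CV)$ only records the divisibility of $\phi_g$, and not that of the trace. In general it is therefore smaller than the order predicted in \cite{FP} for hyperspecial level. For $T_p$ on the modular curve we get $m=\min(0,\lambda)$, while the best exponent is $\min(1,\lambda)$. Duality gives a second normalization, cf. Remark \ref{rem:dual}, but we do not determine the largest order that acts in every weight. We also do not treat wildly ramified groups.

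\subsection{}
The paper is organized as follows. In \S\ref{s:RZ} we prove the permanence properties of valuative rationality. In \S\ref{s:cones} we give a criterion for families with conical slices. In \S\ref{s:LM} we apply it to local models and prove Theorem \ref{thm:LM}. In \S\ref{s:Sh} we prove Theorem \ref{thm:main} and Proposition \ref{prop:weights}.

\subsection{Notations}
We write $X_B$ for the base change of $X$ to a ring $B$, and $\breve E$ for the completed maximal unramified extension of a $p$-adic field $E$. Fields count as valuation rings. From now on, \emph{rational} means valuatively rational when applied to a scheme or a ring.

\section{Riemann--Zariski spaces}\label{s:RZ}

\subsection{Definitions}

\subsubsection{Spaces of valuations}
Let $A$ be a subring of a field $F$. We denote by $\RZ(F/A)$ the set of valuation rings of $F$ which contain $A$. It is a spectral space, with basis the subsets $\RZ(F/A[f_1,\dots,f_n])$. It carries the sheaf $\CO^+(U)=\bigcap_{V\in U}V$. We put
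\[
H^i_+(F/A)=H^i(\RZ(F/A),\CO^+).
\]
Thus $H^0_+(F/A)$ is the integral closure of $A$ in $F$. We also allow $F$ to be a finite product of fields, and then take the disjoint union over the factors. If $F$ is the total ring of fractions of $A$, we write $\RZ(A)$ and $H^i_+(A)$. If all local rings of $A$ are valuation rings, then $\RZ(A)=\Spec A$ as ringed spaces.

If $(F,A)$ is a filtered union of pairs $(F_j,A_j)$, then $\RZ(F/A)=\varprojlim\RZ(F_j/A_j)$. By \cite[Tag 0A37]{St},
\begin{equation}\label{eq:cont}
H^i_+(F/A)=\varinjlim H^i_+(F_j/A_j).
\end{equation}
An inclusion of pairs $(F,A)\subset(F',A')$ induces $\pi\colon\RZ(F'/A')\to\RZ(F/A)$, and \eqref{eq:cont} gives
\begin{equation}\label{eq:stalk}
(R^i\pi_*\CO^+)_V=H^i_+(F'/V\!\cdot\!A').
\end{equation}

\subsubsection{Schemes}
In this section, schemes are quasi-compact, separated and reduced, with finitely many irreducible components. They need not be noetherian. The spaces $\RZ(A)$ for the affine open subschemes of $X$ glue to $\spe\colon\RZ_X\to X$. This is the limit of the birational blow-ups $f\colon Y\to X$ in ideals of finite type, cf. \cite[Ch. II, App. E]{FK}. Hence
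\begin{equation}\label{eq:colim}
R^i\spe_*\CO^+=\varinjlim R^if_*\CO_Y,
\end{equation}
and these sheaves are quasi-coherent. A proper birational map induces an isomorphism of Riemann--Zariski spaces.

\begin{definition}
The scheme $X$ is \emph{(valuatively) rational} if $\CO_X\to R\spe_*\CO^+$ is an isomorphism.
\end{definition}

So a ring $A$ is rational if and only if it is normal and $H^i_+(A)=0$ for $i>0$.

\begin{lemma}\label{lem:finite}
Let $F'$ be a finite \'etale $F$-algebra and $\pi\colon\RZ(F'/A)\to\RZ(F/A)$ the induced map. Then $R^i\pi_*\CO^+=0$ for $i>0$, and the trace of $F'/F$ maps $\pi_*\CO^+$ to $\CO^+$. For $t\in A$, the same holds with $\CO^+$ replaced on both spaces by the radical of $t\CO^+$.
\end{lemma}

\begin{proof}
The integral closure $\ov V$ of a valuation ring $V$ in $F'$ is a Pr\"ufer ring. So the stalk at $V$ is computed on $\RZ(F'/V)=\Spec\ov V$, where both sheaves are quasi-coherent. The trace of an element is a sum of its conjugates. Hence it maps $\ov V$ to $V$, and the radical of $t\ov V$ to the radical of $tV$.
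\end{proof}

\subsection{Rational function fields}

\begin{proposition}\label{prop:curve}
Let $V$ be a valuation ring with fraction field $F$. Let $B$ be a $V$-subalgebra of $F(s)$ with fraction field $F(s)$. Then $H^i_+(B)=0$ for $i>0$.
\end{proposition}

\begin{proof}
A finite set of generators of the field $F(s)$ over $F$ defines a \emph{model}, namely the closure of the corresponding $F(s)$-point in a power of $\BP^1_V$. The limit of the models is $\RZ=\RZ(F(s)/V)$. Models are projective over $V$. Their fibers have dimension at most one, by the dimension inequality for valuations. Recall that a proper map with fibers of dimension at most one has no direct images of quasi-coherent sheaves in degree $\geq2$.

\smallskip
\emph{Step 1. We have $H^1(\RZ,\CO^+)=0$.} The constant sheaf $F(s)$ is flasque, since $\RZ$ is irreducible. So let a finite cover by quasi-compact open sets $U_i$ be given, with $h_i\in F(s)$ such that $h_i-h_j\in\CO^+(U_i\cap U_j)$. We have to find $h\in F(s)$ with $h-h_i\in\CO^+(U_i)$ for all $i$. The data come from an open cover $(Y_i)$ of a model $Y$, with $h_i-h_j$ regular on $Y_i\cap Y_j$. We may assume that $Y_F=\BP^1_F$.

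The stack of stable maps of genus zero and given degree to a power of $\BP^1_\BZ$ is proper over $\BZ$, by \cite{AO}. The valuative criterion gives a faithfully flat extension of valuation rings $V\subset V'$, with fraction field $F'$, and a map $Y'\to Y$ extending $\BP^1_{F'}\to\BP^1_F$. Here $Y'$ is a proper flat $V'$-curve whose geometric fibers are nodal of arithmetic genus zero. Let $Y_i'$ be the preimage of $Y_i$.

Since $H^1(Y',\CO)=0$, there is $h'\in F'(s)$ with $h'-h_i$ regular on $Y'_i$ for all $i$. Since $H^1(\BP^1_F,\CO)=0$, there is $h\in F(s)$ with $h-h_i$ regular on $Y_{i,F}$ for all $i$. The difference $c=h'-h$ is a constant in $F'$. The point $s=0$ extends to a section of $Y'$ over $V'$, and this section lies in one member of the cover, say $Y'_1$. After changing $h$ by an element of $F$, we have $(h-h_1)(0)=0$. Then $c=(h'-h_1)(0)\in V'$. Thus $h-h_i$ is regular on $Y'_i$.

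Now let $W\in U_i$. The subring $W\otimes_VV'$ of $F'(s)$ is faithfully flat over $W$. So there is a valuation ring $W'\supset V'$ of $F'(s)$ with $W'\cap F(s)=W$. Its center on $Y'$ lies in $Y'_i$. Hence $h-h_i\in W$.

\smallskip
\emph{Step 2. Localization.} By \eqref{eq:cont} we may assume that $B$ is finitely generated over $V$. Then $\Spec B$ is open in a model $C$. For a map of models $f\colon Y\to C$, we have $R^if_*\CO_Y=0$ for $i\geq2$. The sheaf $R^1f_*\CO_Y$ vanishes outside the closed set $T$ over which the fibers of $f$ have dimension one. This set meets the closed fiber of $C$ in finitely many points, so it lies in an affine open subscheme $C'$. Sections of $R^1f_*\CO_Y$ over $C'$ extend by zero to $C$. Hence this sheaf is generated by global sections. So is the colimit $R^1\spe_*\CO^+$ over all $Y$. Now the exact sequence
\[
H^1(\RZ,\CO^+)\to H^0(C,R^1\spe_*\CO^+)\to H^2(C,\spe_*\CO^+)=0
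\]
and Step 1 show that $R^1\spe_*\CO^+=0$. Taking sections over $\Spec B$ gives the result.
\end{proof}

\subsection{Permanence properties}

\begin{lemma}\label{lem:bc}
Let $A$ be a domain and $B$ a flat $A$-algebra, reduced with finitely many minimal primes. Suppose that $B\otimes_AV$ is rational for all $V\in\RZ(A)$. Then $H^i_+(B)=H^i_+(A)\otimes_AB$ for all $i$.
\end{lemma}

\begin{proof}
By flatness, $B\otimes_AV$ is the subring $V\!\cdot\!B$ of the total ring of fractions of $B$. So \eqref{eq:stalk} gives $R\pi_*\CO^+=\CO^+\otimes_AB$ for $\pi\colon\RZ(B)\to\RZ(A)$. Now $B$ is a filtered colimit of finite free $A$-modules, and cohomology on a spectral space commutes with filtered colimits.
\end{proof}

\begin{proposition}\label{prop:perm}\leavevmode
\begin{enumerate}
\item[\rm(i)] Let $X'\to X$ be smooth and surjective. Then $X$ is rational if and only if $X'$ is.
\item[\rm(ii)] Let $X$ be flat of finite type over the ring of integers of a $p$-adic field $E$. Then $X$ is rational if and only if $X_{O_{\breve E}}$ is.
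\item[\rm(iii)] Let $X$ be normal. Let $\pi\colon X'\to X$ be finite, and suppose that it induces an \'etale extension of function rings, of degree $n$ invertible on $X$. If $X'$ is rational, so is $X$.
\item[\rm(iv)] Let $B$ be a $\BZ$-graded ring with a homogeneous unit of positive degree. If $B$ is rational, so is $B_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) It suffices to show that $R^i\spe_*\CO^+$ commutes with smooth pull-back. We may assume that $X=\Spec A$ is integral, and that $X'=\Spec B$ with $B$ either \'etale over $A$ or equal to $A[s]$. Then Lemma \ref{lem:bc} applies. Indeed, the local rings of an \'etale algebra over a valuation ring are valuation rings, and the normal ring $V[s]$ is rational by Proposition \ref{prop:curve}.

(ii) By N\'eron desingularization \cite[Ch. 3]{BLR}, $O_{\breve E}$ is a filtered union of smooth $O_E$-subalgebras. By the proof of (i) and \eqref{eq:cont}, $R^i\spe_*\CO^+$ commutes with this faithfully flat base change.

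(iii) By Lemma \ref{lem:finite}, the trace divided by $n$ makes $R\spe_*\CO^+$ a direct summand of $\pi_*\CO_{X'}$. So it is concentrated in degree zero.

(iv) The ring $B$ is a finite product of normal domains, and its idempotents have degree zero. So we may assume that it is a domain. Inverting all non-zero homogeneous elements gives a ring $F_0[s^{\pm1}]$. Because of the homogeneous unit, $F_0$ is the fraction field of $B_0$. In particular $B_0=B\cap F_0$ is normal.

Consider $\pi\colon\RZ(B)\to\RZ(B_0)$. By \eqref{eq:stalk} and Proposition \ref{prop:curve}, $R^i\pi_*\CO^+=0$ for $i>0$. The stalk of $\pi_*\CO^+$ at $V$ is the integral closure of the graded ring $V\!\cdot\!B$. It is a graded subring of $F_0[s^{\pm1}]$. Its part of degree zero is integral over $(V\!\cdot\!B)_0=V$, hence equal to $V$. So projection to degree zero splits $\CO^+\to\pi_*\CO^+$, and $H^i_+(B_0)$ injects into $H^i_+(B)$.
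\end{proof}

\section{Conical degenerations}\label{s:cones}

\subsection{Definitions and statement of the criterion}
Let $\fo$ be a complete discrete valuation ring with uniformizer $\varpi$, fraction field $L$, and algebraically closed residue field $k$ of characteristic $p$. Put $\Lambda=\fo[y]$.

\subsubsection{The good locus}\label{sss:good}
A \emph{degeneration} is a flat separated $\Lambda$-scheme $X$ of finite type which is smooth over $\Lambda[1/y]$. Its \emph{closed fiber} $X_0$ is defined by $\varpi=y=0$. A \emph{test ring} is a $\Lambda$-algebra $V$ which is a valuation ring and in which $y\neq0$. Then $X_V$ is flat over $V$ with smooth generic fiber, so \S\ref{s:RZ} applies to it.

We call $X$ \emph{universally rational} if $X_V$ is rational for every test ring $V$. The \emph{good locus} of $X$ is its largest universally rational open subscheme. By Proposition \ref{prop:perm} (i), and since smooth maps are open, the good locus commutes with smooth pull-back. It contains the locus $y\neq0$.

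\subsubsection{Cones}
A \emph{cone} is the spectrum of a finitely generated $\Lambda$-algebra $R$ with a grading $R=\bigoplus_{m\geq0}R_m$ such that $R_0=\fo$ and $y\in R_1$. Its \emph{vertex} is the closed point defined by $(\varpi,R_+)$.

\begin{theorem}\label{thm:crit}
Let $\CM$ be a degeneration which is proper over $\Lambda$. Assume the following.
\begin{enumerate}
\item[\rm(1)] A smooth $\Lambda$-group scheme $\CP$ acts on $\CM$. It has finitely many orbits on $\CM_0$, and the orbit maps are separable.
\item[\rm(2)] Each of these orbits contains the vertex of a cone which is open in $\CM$.
\item[\rm(3)] The closed fiber $\CM_0$ is Frobenius split.
\end{enumerate}
Then $\CM$ is universally rational.
\end{theorem}

We give the proof in \S\ref{ss:proofcrit}, after treating a single cone.

\subsection{The case of a cone}

\begin{proposition}\label{prop:cone}
Let $\Sigma=\Spec R$ be a cone which is a degeneration. Suppose that $U=\Sigma\smallsetminus V(R_+)$ is universally rational, and that $\ov R=R/(\varpi,y)$ is $F$-pure at the vertex. Then $\Sigma$ is universally rational.
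\end{proposition}

\begin{proof}
\emph{Step 1. We have $H^i_{R_+}(R)_m=0$ for all $i$ and all $m\geq0$.} The local cohomology of a finitely generated graded $R$-module has graded pieces which are finite over $\fo$ and which vanish in large degree. By $F$-purity, Frobenius is injective on $H^i_{R_+}(\ov R)$. It multiplies degrees by $p$. So $H^i_{R_+}(\ov R)_m=0$ for $m>0$. By flatness over $\Lambda$, there are exact sequences
\[
H^{i-1}_{R_+}(\ov R)_{m+1}\to H^i_{R_+}(R/\varpi)_m\xrightarrow{\ y\ }H^i_{R_+}(R/\varpi)_{m+1}.
\]
Descending induction gives $H^i_{R_+}(R/\varpi)_m=0$ for $m\geq0$. Since $H^i_{R_+}(R)_m/\varpi$ injects into this group, Nakayama's lemma proves the claim.

\smallskip
\emph{Step 2. The weighted blow-up.} Let $\wt\Sigma=\Proj\bigoplus_{n\geq0}R_{\geq n}$. It is projective over $\Sigma$, and an isomorphism over $U$. It is covered by the spectra of the rings $R[1/f]_{\geq0}$, for $f$ homogeneous of positive degree. Its \v Cech complex is therefore the part of degree $\geq0$ of the \v Cech complex of $U$. By Step 1, $R\Gamma(\wt\Sigma,\CO)=R$.

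Let $s$ be a variable of degree $-1$. The rule $r\mapsto rs^{\deg r}$ gives an isomorphism
\begin{equation}\label{eq:chart}
R[1/f]_{\geq0}\simeq\big(R[1/f][s]\big)_0,
\end{equation}
which sends $y$ to $ys$. The ring $R[1/f][s]$ is flat over $\fo[y,s]$, hence over $\fo[ys]$. So its direct summand \eqref{eq:chart} is flat over $\Lambda$. It follows that, for every test ring $V$,
\begin{equation}\label{eq:blowup}
R\Gamma(\wt\Sigma_V,\CO)=R\otimes_\Lambda V.
\end{equation}

\smallskip
\emph{Step 3. The scheme $\wt\Sigma_V$ is rational.} Let $y_0$ be the image of $y$ in $V$, and put $C=V[y,s]/(ys-y_0)$. We regard $C$ as a $\Lambda$-algebra through the \emph{variable} $y$. By \eqref{eq:chart}, $\wt\Sigma_V$ is covered by the spectra of the rings $B_0$, where
\[
B=R[1/f]\otimes_\Lambda C.
\]
The ring $C=V[s^{\pm1}]\cap V[(y_0/s)^{\pm1}]$ is normal. By Proposition \ref{prop:curve} it is rational. Every $W\in\RZ(C)$ is a test ring through $y\mapsto y_0/s$. Hence $B\otimes_CW=R[1/f]\otimes_\Lambda W$ is rational, by the assumption on $U$. Lemma \ref{lem:bc} shows that $B$ is rational. Since $f$ is a homogeneous unit of $B$, the ring $B_0$ is rational by Proposition \ref{prop:perm} (iv).

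Finally, $\wt\Sigma_V\to\Sigma_V$ is a proper map of flat $V$-schemes. It is an isomorphism on generic fibers because $y\in R_+$. So the two schemes have the same Riemann--Zariski space. By Step 3 and \eqref{eq:blowup}, the cohomology of $\CO^+$ on this space is $R\otimes_\Lambda V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}\label{ss:proofcrit}
Let $T\subset\CM$ be the complement of the good locus. The action map and the projection $a,q\colon\CP\times_\Lambda\CM\to\CM$ are both smooth. So $a^{-1}(T)=q^{-1}(T)$ by \S\ref{sss:good}. Suppose that $T\neq\emptyset$. It lies in $y=0$, so it is proper over $\fo$ and meets $\CM_0$. Choose an orbit $\Omega$ which is open in $T\cap\CM_0$. Let $w\in\Omega$ be the vertex of an open cone $\Spec R'$.

\subsubsection{The slice}
Choose homogeneous elements $f_1,\dots,f_\ell\in R'_+$ which restrict to a regular system of parameters of $\Omega$ at $w$. Put $R=R'/(f_1,\dots,f_\ell)$. Then $\Sigma=\Spec R$ is a cone, and $w$ is an isolated point of $\Sigma\cap\Omega$.

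The map $a\colon a^{-1}(\Sigma)\to\Sigma$ is smooth. The map $q\colon a^{-1}(\Sigma)\to\CM$ is smooth at $(1,w)$. Indeed, its source is cut out in a smooth $\CM$-scheme by the functions $f_i\circ a$. Their differentials along the fiber over $w$ are independent, because the orbit map is separable. Let $Y$ be an open neighborhood of $(1,w)$ in $a^{-1}(\Sigma)$ on which $q$ is smooth, and let $\Sigma'=a(Y)$. We obtain smooth maps
\[
\Sigma'\xleftarrow{\ a\ }Y\xrightarrow{\ q\ }\CM .
\]
Hence the open neighborhood $\Sigma'$ of $w$ is a degeneration, with good locus $\Sigma'\smallsetminus T$. Its closed fiber is $F$-pure by (3), since $F$-purity is local for the smooth topology.

\subsubsection{Conclusion}
The grading gives an action of $\fo^\times$ on $\Sigma$. As $k$ is infinite, every stable closed subset is defined by a homogeneous ideal, and so contains $w$ unless it is empty. Therefore the translates of $\Sigma'$ cover $\Sigma$, and $\Sigma$ is a degeneration.

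Let $T_\Sigma$ be the complement of the good locus of $\Sigma$. It is stable under $\fo^\times$, because rescaling $y$ by a unit permutes the test rings. Near $w$, its special fiber is $\Sigma\cap\Omega=\{w\}$. Being defined by a homogeneous ideal, this special fiber is $\{w\}$ altogether. So the closed subset of $\Proj R$ defined by $T_\Sigma$ has empty special fiber. It is then empty, since $\Proj R$ is proper over $\fo$.

Thus $\Sigma\smallsetminus V(R_+)$ is universally rational. By Proposition \ref{prop:cone}, so is $\Sigma$. This gives $w\notin T$, a contradiction.\qed

\section{Local models}\label{s:LM}

In this section we prove Theorem \ref{thm:LM}.

\subsection{The two-parameter family}

\subsubsection{The group scheme}
We recall the construction of \cite[\S\S3, 4]{PZ} after base change to $\breve\BZ_p$. Let $H$ be the pinned split form of $G$, and let $e$ be the degree of the splitting field of $G$ over $\breve\BQ_p$. Put $u=v^e$. The group $\und G$ over $\breve\BZ_p[u^{\pm1}]$ is obtained from $H$ over $\breve\BZ_p[v^{\pm1}]$ by descent along a pinned automorphism $\gamma$. Let $S$ be the neutral component of the fixed points of $\gamma$ in the maximal torus of $H$. We may assume that $\CG$ belongs to a point $x$ of the apartment $X_*(S)_\BR$.

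There is a smooth affine extension $\und\CG$ of $\und G$ over $\breve\BZ_p[u]$ which contains $S$. It specializes to $\CG$ at $u=p$. For a field $\kappa$ over $\breve\BZ_p$, its base change to $\kappa[\![u]\!]$ is the parahoric group scheme attached to $x$.

Rescaling $v$ defines an action of $\BG_m$ on $\und G$, and this action extends to $\und\CG$. Indeed, $\und\CG$ is normal, so a function on $\und G$ extends to $\und\CG$ as soon as it does so in characteristic zero. There the parahoric subgroup is stable under rescaling, because its torus part and its affine root subgroups are.

\subsubsection{The family}\label{sss:family}
Let $N$ be a multiple of $e$ prime to $p$, to be fixed in \S\ref{sss:weights}. Let $\fo$ be the ring of integers of $L=\breve E'(p^{1/N})$, and keep the notation of \S\ref{s:cones}. Let $\Gr$ be the Beilinson--Drinfeld Grassmannian of $\und\CG$-torsors with a trivialization away from $u=y^N$. It is ind-projective over $\Lambda$, by \cite[Prop. 6.5]{PZ}.

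Over $\Lambda[1/y]$, the root $v=y^{N/e}$ identifies $\Gr$ with the affine Grassmannian of $H$. The latter contains the orbit of $\mu$, a partial flag scheme. Let $\CM\subset\Gr$ be its scheme-theoretic closure. This is an integral projective $\Lambda$-scheme which is smooth over $\Lambda[1/y]$. It has the following symmetries.
\begin{itemize}
\item The positive loop group of $\und\CG$ acts on $\CM$ through a smooth quotient $\CP$ of finite type.
\item The torus $S\times\BG_m$ acts on $\CM$. Here $t\in\BG_m$ replaces a loop $g(v)$ by $g(t^{N/e}v)$, and so moves the point $y$ to $t^{-1}y$.
\item The determinant line bundle of the adjoint representation gives a relatively ample line bundle $\CL$ on $\CM$, cf. \cite[\S9.2]{PZ}, \cite[\S4]{Zh}. By construction it is equivariant for $S\times\BG_m$.
\end{itemize}

\subsubsection{Results in equal characteristic}\label{sss:known}
For $\kappa=k$ or $L$, let $\RA_\kappa$ be the admissible locus. This is the reduced union of the Schubert varieties, indexed by the $\mu$-admissible set, in the partial affine flag variety of $\und\CG$ over $\kappa$. The index set is the same for both fields, and its elements have representatives over $\breve\BZ_p(\!(u)\!)$, cf. \cite[\S9.2]{PZ}. We use two facts, which rely on our hypotheses on $G$.
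\begin{itemize}
\item[(A)] Let $\CM^\kappa$ be the closure of $\CM\otimes_\Lambda\kappa[y^{\pm1}]$ in $\Gr\otimes_\Lambda\kappa[y]$. Its scheme-theoretic fiber at $y=0$ is $\RA_\kappa$. This is the main geometric result of \cite{Zh}; see also \cite[Thm. 1.1]{FHLR}.
\item[(B)] Every Schubert variety over $k$ is Frobenius split, compatibly with its Schubert subvarieties, cf. \cite[\S\S8, 9]{PR}, \cite[\S4]{FHLR}. Hence $\RA_k$ is Frobenius split.
\end{itemize}

\begin{proposition}\label{prop:flat}
The scheme $\CM$ is flat over $\Lambda$, and $\CM_0=\RA_k$.
\end{proposition}

\begin{proof}
By (A), the schemes $\RA_k$ and $\RA_L$ have the same Hilbert polynomial for $\CL$, namely that of the flat family $\CM[1/y]$. The closure of $\RA_L$ in $\CM$ is flat over $\fo$. It is stable under $\CP$ and contains the representatives of the admissible elements. So its special fiber contains $\RA_k$, and is therefore equal to $\RA_k$. Hence, for large $n$, the spaces $H^0(\RA_k,\CL^n)$ and $H^0(\RA_L,\CL^n)$ have the same $\BG_m$-character.

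Let $Q_n=H^0(\CM,\CL^n)$. Its weight spaces are finite free $\fo$-modules. For large $n$ we have
\[
Q_n\otimes_\fo L=H^0(\CM^L,\CL^n),\qquad Q_n\otimes_\fo k\twoheadrightarrow H^0(\CM^k,\CL^n).
\]
Moreover $H^0(\CM^\kappa,\CL^n)$ is a graded free $\kappa[y]$-module with quotient $H^0(\RA_\kappa,\CL^n)$ modulo $y$. So the source and the target of the surjection have the same character, and it is an isomorphism. Thus $\CM\otimes_\fo\kappa=\CM^\kappa$ for both fields. These schemes are flat over $\kappa[y]$, and $\CM$ is flat over $\fo$. We conclude by the fiberwise criterion for flatness and (A).
\end{proof}

\subsection{Conical charts}

\subsubsection{Weights on tangent spaces}\label{sss:weights}
Each $\CP$-orbit in $\RA_k$ is a Schubert cell, and its orbit map is separable. It contains a point $w$ which comes from the Iwahori--Weyl group and is fixed by $S\times\BG_m$.

The Lie algebra of $\und G$ over $k(\!(u)\!)$ is $(\Lie H\otimes k(\!(v)\!))^\gamma$. To a vector of $S$-weight $\alpha$ and degree $j$ in $v$, attach the affine function $\psi=\alpha+j/e$ on the apartment. The parahoric Lie algebra at $w(x)$ is topologically spanned by the vectors with $\psi(w(x))\geq0$. The tangent space of the affine flag variety at $w$ is the quotient by this subalgebra. Hence the finitely many $\psi$ which occur in $T_w\RA_k$ satisfy $\psi(w(x))<0$.

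These inequalities persist at a nearby point $\xi_w\in X_*(S)\otimes\BZ_{(p)}$. We now fix $N$ such that $N\xi_w\in X_*(S)$ for each of the finitely many $w$. The cocharacter $t\mapsto((N\xi_w)(t),t)$ of $S\times\BG_m$ acts on $T_w\RA_k$ with the negative weights $N\psi(\xi_w)$. It acts on the $y$-line with weight $-1$.

\begin{lemma}\label{lem:chart}
The point $w$ is the vertex of a cone which is open in $\CM$.
\end{lemma}

\begin{proof}
Choose a weight vector in $H^0(\CM,\CL^n)$, for some $n>0$, which does not vanish at $w$. Its non-vanishing locus is a stable affine neighborhood $\Spec R$ of $w$. Grade the noetherian domain $R$ by the above cocharacter, with the sign for which $y$ has degree one.

Let $\fm$ be the maximal ideal of $w$. By \S\ref{sss:weights} and Proposition \ref{prop:flat}, $\fm/\fm^2$ is spanned by $\varpi$ and by elements of positive degree. So each $R/\fm^j$ is generated over $\fo$ by elements of positive degree. Since $\bigcap\fm^j=0$, the ring $R$ has no elements of negative degree, and $R_0$ embeds in $\varprojlim(R/\fm^j)_0$. The complete ring $\fo$ surjects onto this limit. Hence $R_0=\fo$.
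\end{proof}

\subsection{Proof of Theorem \ref{thm:LM}}
By Proposition \ref{prop:flat}, $\CM$ is a degeneration. The hypotheses of Theorem \ref{thm:crit} hold by \S\ref{sss:weights}, Lemma \ref{lem:chart} and (B). So $\CM$ is universally rational.

Take the test ring $\fo$, with $y\mapsto p^{1/N}$. The scheme $\CM_\fo$ is flat over $\fo$, so it is the closure of the orbit of $\mu$ in the Grassmannian at $u=p$. By the definition of the local model \cite[Def. 7.1]{PZ}, this means that $\CM_\fo=\Mloc\otimes_{O_E}\fo$. Hence $\Mloc\otimes_{O_E}\fo$ is rational. Then $\Mloc\otimes_{O_E}O_{\breve E'}$ is normal by faithfully flat descent. The degree of $L/\breve E'$ divides $N$, so the theorem follows from Proposition \ref{prop:perm} (iii) and (ii).\qed

\begin{remark}
Let $f\colon Y\to\Mloc$ be proper and birational with $Y$ regular, for example as in \cite{YZZ}. Then $Rf_*\CO_Y=\CO_{\Mloc}$. Indeed, for a blow-up $h\colon Y'\to Y$ we have $h_*\omega_{Y'}=\omega_Y$ by \cite[\S4]{LT}. By duality, $\CO_Y\to Rh_*\CO_{Y'}$ splits. So $R^if_*\CO_Y$ injects into the colimit \eqref{eq:colim}.
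\end{remark}

\section{Shimura varieties}\label{s:Sh}

We return to the notation of \S\ref{ss:setup}.

\subsection{Cohomology of the integral models}

\subsubsection{Local structure}\label{sss:inputs}
We use the following known facts.
\begin{itemize}
\item[(C)] Every closed point of the special fiber of $\CS$ has an \'etale neighborhood which is \'etale over $\Mloc\otimes_{O_E}O$, cf. \cite[Thm. 0.2]{KP}.
\item[(D)] For Hodge type, $\ov\CS$ is projective over $O$. \'Etale locally, the pair $(\ov\CS,D)$ is \'etale over a pair $(C\times\BA^r,\{t_1\cdots t_r=0\})$. The universal abelian scheme extends to a semi-abelian scheme over $\ov\CS$, which is abelian exactly over $\CS$. See \cite[\S4.1]{Ma}, \cite[\S2]{LS}.
\end{itemize}

In case (b), let $\CJ\subset\CO^+$ be the radical of the ideal $\spe^*\CO(-D)$.

\begin{proposition}\label{prop:compare}
The scheme $X$ is rational. In case {\rm (b)}, we also have $R\spe_*\CJ=\CO(-D)$.
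\end{proposition}

\begin{proof}
The generic fiber of $\CS$ is smooth. So $\CS$ is rational by (C), Theorem \ref{thm:LM} and Proposition \ref{prop:perm} (i). Let $U\to C\times\BA^r$ be a chart as in (D). The smooth maps $U\to C$ and $U\smallsetminus D\to C$ have the same image. Since $U\smallsetminus D$ is rational, so is this image, and hence so is $U$. Thus $\ov\CS$ is rational.

The last assertion is local, so let $D$ be given by an equation $t$. The sheaf $\CJ$ is the increasing union of the sheaves $\CJ_n=\{f\mid f^n\in t\CO^+\}$, for $n$ prime to $p$. Consider $\pi\colon X_n=\Spec\CO_X[s]/(s^n-t)\to X$. \'Etale locally, $X_n$ is $C\times\{s^n=t_1\cdots t_r\}$. For $r\geq1$, this is the quotient of $C\times\BA^r$ by the kernel of the product map $\mu_n^r\to\mu_n$. So $X_n$ is rational by Proposition \ref{prop:perm} (i) and (iii). By Lemma \ref{lem:finite},
\[
R\spe_*(\pi_*\CO^+)=\pi_*\CO_{X_n}.
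\]
Both sides are graded by $\BZ/n\BZ$. In the degree of $s^{-1}$, this identity reads $s^{-1}R\spe_*\CJ_n=s^{n-1}\CO_X$. Hence $R\spe_*\CJ_n=t\CO_X$, and we pass to the union.
\end{proof}

Put $\CV^+=\spe^*\CV$. The projection formula now gives
\begin{equation}\label{eq:compare}
R\Gamma(X,\CV)=R\Gamma(\RZ_X,\CV^+),\qquad R\Gamma(X,\CV(-D))=R\Gamma(\RZ_X,\CJ\CV^+).
\end{equation}

\subsection{Traces}\label{ss:traces}

\subsubsection{Finite covers}\label{sss:covers}
Let $F$ be the ring of rational functions on $X$, so that $\RZ=\RZ_X$ is open in $\RZ(F/O)$. For a finite \'etale $F$-algebra $F'$, let $\RZ'$ be the preimage of $\RZ$ in $\RZ(F'/O)$. We call $\pi\colon\RZ'\to\RZ$ a \emph{finite cover}. Let $\CE$ be a finite locally free $\CO^+$-module on $\RZ$. By Lemma \ref{lem:finite}, $R\pi_*\pi^*\CE=\pi_*\pi^*\CE$. The inclusion and the trace therefore induce maps
\[
R\Gamma(\RZ,\CE)\xrightarrow{\ \pi^*\ }R\Gamma(\RZ',\pi^*\CE)\xrightarrow{\ \pi_!\ }R\Gamma(\RZ,\CE).
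\]
The same construction applies to finite covers of $\RZ'$. We have:
\begin{itemize}
\item[(T1)] Both maps are functorial in $\CE$ and transitive in towers.
\item[(T2)] If $F'/F$ has degree $n$, then $\pi_!\pi^*=n$.
\item[(T3)] Let $\rho\colon\RZ''\to\RZ$ be the cover given by $F''$. Let $\rho'$ and $\pi'$ be the maps to $\RZ'$ and $\RZ''$ from the cover given by $F'\otimes_FF''$. Then $\rho^*\pi_!=\pi'_!\rho'^*$.
\end{itemize}
Indeed, all higher direct images to $\RZ$ vanish. So each of these identities is obtained by applying $R\Gamma(\RZ,-)$ to an identity between maps of sheaves on $\RZ$. These sheaves are subsheaves of the constant sheaves given by their generic stalks. On generic stalks the identities are standard properties of the trace of an \'etale algebra.

In case (b), define $\CJ$ on each finite cover as the radical of the pull-back of $\CO(-D)$. By the last assertion of Lemma \ref{lem:finite}, all of the above also holds for the sheaves $\CJ\CE$.

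\begin{lemma}\label{lem:proper}
Both maps $p_1,p_2\colon\RZ_{X_g}\to\RZ_X$ are finite covers. In case {\rm (b)}, they define the same ideal $\CJ$ on $\RZ_{X_g}$.
\end{lemma}

\begin{proof}
For the first assertion we need that $p_1,p_2\colon X_g\to X$ are proper. This is clear if $X$ is proper. Now assume that the datum is of Hodge type. Over a noetherian normal scheme, a homomorphism of semi-abelian schemes given on a dense open subscheme extends uniquely, by \cite[Ch. I, Prop. 2.7]{FC}. Apply this to multiples of the universal quasi-isogeny and of its inverse. We see that the two semi-abelian schemes on $\ov\CS_g$ are isogenous. Hence $p_1^{-1}(D)=p_2^{-1}(D)$ as sets. This proves the second assertion. It also gives $\CS_g=p_1^{-1}(\CS)=p_2^{-1}(\CS)$, so both maps $\CS_g\to\CS$ are proper.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The scheme $X_g$ is normal. So $a\in\fa_\CV(g)$ if and only if $a\phi_g$ maps $p_2^*\CV^+$ into $p_1^*\CV^+$ on $\RZ_{X_g}$. For such $a$, we use \eqref{eq:compare} and Lemma \ref{lem:proper} to define
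\[
T(a[KgK])=p_{1!}\circ a\phi_g\circ p_2^*\ \in\ \End_{\mathrm D(O)}\big(R\Gamma(X,\CV)\big).
\]
This extends to an $O$-linear map on $\CH(\CV)$, with $T([K])=1$.

Write $[KgK]\cdot[Kg'K]=\sum_hc_h[KhK]$, with integers $c_h>0$. By our assumption on the center, the Shimura tower is a $K$-torsor over $\Sh_K$. Hence there is a finite \'etale map
\[
q\colon\ \Sh_g\times_{p_2,\Sh_K,p_1}\Sh_{g'}\longrightarrow\coprod_h\Sh_h
\]
of degree $c_h$ over $\Sh_h$. It is compatible with the two outer projections, and it pulls $\phi_h$ back to the composite of $\phi_g$ and $\phi_{g'}$.

Let $a\in\fa_\CV(g)$ and $a'\in\fa_\CV(g')$. Then $aa'\phi_h$ respects the lattices after pull-back to the surjective finite cover given by $q$. So it respects them on $\RZ_{X_h}$, and $aa'\in\fa_\CV(h)$. Thus $\CH(\CV)$ is a subalgebra. By (T3) and (T1), and then by (T2),
\[
T(a[KgK])\circ T(a'[Kg'K])=\sum_hp_{1!}\circ q_!q^*\circ aa'\phi_h\circ p_2^*=\sum_hc_h\,T(aa'[KhK]).
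\]
So $T$ is a homomorphism of algebras. The same argument with $\CJ\CV^+$ treats $\CV(-D)$.

It remains to compare with the usual operators. By construction, $T(a[KgK])$ is given by pull-back to $X_g$, the map $a\phi_g$, and a morphism
\[
Rp_{1*}\CO_{X_g}\longrightarrow R\spe_*(p_{1*}\CO^+)\longrightarrow R\spe_*\CO^+=\CO_X
\]
which is the usual trace at the generic points. After inverting $p$, the scheme $X$ is smooth. By duality, such a morphism is then a section of the torsion-free sheaf $\omega_{X_g}\otimes p_1^*\omega_X^{-1}$. So it is determined by its restriction to the generic points, and it agrees with the classical trace. The same reasoning applies to $\CV(-D)$.\qed

\begin{remark}\label{rem:dual}
Suppose that $X$ is proper. It is Cohen--Macaulay by \cite{HR} and \S\ref{sss:inputs}; let $\omega_{X/O}$ be its dualizing sheaf. By Grothendieck duality, the image of $\CH(\CV)$ under $[KgK]\mapsto[Kg^{-1}K]$ acts on $R\Gamma(X,\CV^\vee\otimes\omega_{X/O})$. In case (b) it also acts on $R\Gamma(X,\CV^\vee\otimes\omega_{X/O}(D))$. In particular, the full integral Hecke algebra acts on the cohomology of $\omega_{X/O}$.
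\end{remark}

\subsection{The Hodge bundle}
We end with the proof of Proposition \ref{prop:weights}. It uses a standard estimate for isogenies.

\begin{lemma}\label{lem:isog}
Let $V$ be a discrete valuation ring of mixed characteristic, with valuation normalized by ${\rm val}(p)=1$. Let $f\colon A\to A'$ be a quasi-isogeny of semi-abelian $V$-schemes of dimension $d$ with abelian generic fibers. Let $a_1\leq\dots\leq a_{2d}$ be the valuations of its elementary divisors on $p$-adic Tate modules, and $e_1\leq\dots\leq e_d$ those of $f^*$ on invariant differentials. Then, for $1\leq j\leq d$,
\[
e_1+\dots+e_j\geq a_1+\dots+a_j,\qquad e_j+\dots+e_d\leq a_{d+j}+\dots+a_{2d}.
\]
\end{lemma}

\begin{proof}
The second family of inequalities is the first one for $f^{-1}$. The first says that $\wedge^jf^*$ is divisible by $p^{a_1+\dots+a_j}$. We may assume that $V$ is complete and that $f$ is an isogeny of $p$-power degree.

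Suppose first that $f$ has degree $p^h$ and that its kernel is killed by $p$. Then $f'f=p$ for an isogeny $f'$ of degree $p^{2d-h}$. In particular $0\leq e_i\leq1$. The cokernel of $f'^*$ is the module of invariant differentials of the finite part of $\ker f'$. For a finite flat commutative group scheme, the Fitting ideal of this module contains the order of the group, cf. \cite[\S3]{Fa}. So $\sum_i(1-e_i)\leq2d-h$. It follows that
\[
e_1+\dots+e_j\geq\max(0,\,j-2d+h).
\]

In general, filter the kernel on the generic fiber by its $p^r$-torsion subgroups, and pass to connected N\'eron models. This factors $f$ into isogenies of the previous kind, with $h_r=\#\{i\mid a_i\geq r\}$. The bounds for $\wedge^j$ add up under composition, and
\[
\sum_{r\geq1}\max(0,\,j-2d+h_r)=\sum_{r\geq1}\#\{i\leq j\mid a_i\geq r\}=a_1+\dots+a_j.\qedhere
\]
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:weights}}
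Since $X_g$ is normal, it suffices to check that $p^{-m}\phi_g$ is regular at the points of codimension one. At a point of characteristic zero, the quasi-isogeny induces an isomorphism of Hodge bundles. At a point of characteristic $p$, we diagonalize the map on Hodge bundles and use the notation of Lemma \ref{lem:isog}. The weights of $\omega^\lambda$ lie in the convex hull of the permutations of $\lambda$. So all entries of $\phi_g$ have valuation at least $\sum_i\lambda_ie_i$. Partial summation and Lemma \ref{lem:isog} give
\[
\sum_{\lambda_i\geq0}\lambda_ie_i\geq\sum_{\lambda_i\geq0}\lambda_ia_i,\qquad
\sum_{\lambda_i<0}\lambda_ie_i\geq\sum_{\lambda_i<0}\lambda_ia_{d+i}.
\]
The two right-hand sides add up to $m$.\qed

\end{document}
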